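\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{slem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The gluing conjecture for Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spaces obtained from finitely many compact $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$ by an arbitrary identification of boundary points. We prove that such a space has curvature $\ge\kappa$ if and only if its tangent cones are nonnegatively curved $n$-dimensional cones. This settles the Gluing Conjecture of N.~Li in every dimension. It was known in dimension two, and more generally when the corners along which the pieces meet form a discrete set.
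\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the question of when gluing preserves a lower curvature bound. The subject goes back to Alexandrov's gluing theorem for surfaces. In higher dimensions, Perelman \cite{Per} proved that the double of an Alexandrov space is an Alexandrov space, and Petrunin \cite{P1} extended this to two spaces glued by an isometry of their boundaries. Kosovskii \cite{Ko} treated Riemannian manifolds with nonconvex boundaries, and Mitsuishi \cite{Mi} treated isometric involutions of extremal subsets of codimension one.

In those results a point is identified with at most one other point. When several pieces meet along a corner, a condition on angles must enter, as one sees from polyhedra.

Let $X$ be a disjoint union of finitely many compact Alexandrov spaces of dimension $n\ge2$ and curvature $\ge\kappa$. Given an equivalence relation on $\pa X$, let $Y$ be the quotient of $X$ with the quotient length metric, points at distance zero being identified. We assume that $Y$ is connected, and say that $Y$ is \emph{glued from} $X$. Let $\pi:X\to Y$ be the projection. The angle condition is the following.
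\begin{itemize}
\item[(T)] For every $y\in Y$ and $r_i\to0$, a subsequence of $(r_i^{-1}Y,y)$ converges to an $n$-dimensional nonnegatively curved Alexandrov space which is a Euclidean cone with vertex at the base point.
\end{itemize}
N.~Li posed the next conjecture in \cite{Li1}. We use the formulation of \cite[Conjecture 3.1]{Li3}, except that we do not require tangent cones to be unique.

\begin{conj}[Gluing Conjecture]\label{conj}
$Y$ is an Alexandrov space if and only if $\pi$ preserves the lengths of curves and (T) holds.
\end{conj}

The necessity was proved in \cite{Li1}. Ge and Li \cite{GL} described the gluing near almost regular boundary points. They proved the sufficiency when the remaining points of the glued boundary form a discrete set, and in particular for $n=2$. For $n\ge3$ this assumption already excludes three pieces meeting along an edge. Our main result is as follows.

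\begin{thm}\label{thm:main}
Let $Y$ be glued from $X$. Then $Y$ is an $n$-dimensional Alexandrov space with curvature $\ge\kappa$ if and only if {\rm (T)} holds. In this case $\pi$ preserves the lengths of curves. In particular, Conjecture \ref{conj} is true.
\end{thm}

The problem is to remove a singular set of codimension two, knowing the tangent cones but no rate of convergence to them. Tangent cones alone do not suffice for this.

\begin{ex}
Let $\varphi$ be the continuous subharmonic potential of the standard measure on the middle-third Cantor set in $\R^2$. The metric $e^{2\varphi}(dx^2+dy^2)$ is flat outside a closed set of length zero, and all of its tangent cones are Euclidean. Its curvature measure is negative and singular, so it has no lower curvature bound.
\end{ex}

Our treatment of the faces follows the method by which Yamaguchi and Zhang \cite{YZ} determined the limits of inradius collapsed manifolds. Their limit is a glued space which is known to be an Alexandrov space, and they read the gluing map from its tangent cones. The differential of the gluing map preserves norms, non-branching of geodesics forces the sheets at a point to be opposite, and the gluing turns out to be the quotient by an isometric involution. We argue in the reverse direction, from the tangent cones to the space. The involution disposes of the faces. At the corners, non-branching in the tangent cones shows that almost no geodesic which leaves a piece transversally passes through a corner.

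Geodesics tangent to a corner may change pieces infinitely often, and we do not study them directly. We use instead that the Ricci curvature in any direction is a sum of sectional curvatures of planes containing a transversal direction. This allows us to carry Bochner's inequality across the corners.

Removing a small set through Bochner's inequality is a known strategy; see \cite{Ho}, and \cite{AS} for sets of larger codimension. In \cite{Ho} the Lipschitz continuity of eigenfunctions is a hypothesis, while here the corresponding estimate is the main difficulty. The passage from almost everywhere convexity to a curvature bound follows \cite{P4} and \cite{Li2}.

The paper is organized as follows.

In Section \ref{sec:prelim} we collect the known results that we use.

In Section \ref{sec:limit} we suppose that the set $Z$ where the curvature bound fails is nonempty. We choose a point of $Z$ near which the gluing is uniformly conical, and show that $Z$ has codimension at least two there.

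In Section \ref{sec:trans} we study transversal geodesics.

In Section \ref{sec:bochner} we estimate the flux of $|\nabla u|^2$ into $Z$ for solutions of $\Delta u=\lambda^2u$. We deduce that these solutions have bounded gradient and square integrable Hessian.

In Section \ref{sec:proof} we obtain a Laplacian comparison and prove Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We use the following conventions.
\begin{itemize}
\item Distances are written $|xy|$ or $|x,y|$, and $d_a=|a,\cdot\,|$. Geodesics are minimizing.
\item $\vol$ is the Hausdorff measure of the top dimension, and $\fint$ is the mean value.
\item For vectors in a cone, $\ip{\xi}{\eta}=|\xi||\eta|\cos\angle(\xi,\eta)$. The vertex is denoted by $o$.
\item The \emph{density} of a cone is the volume of its unit ball divided by that of the Euclidean unit ball.
\end{itemize}

\subsection{Alexandrov spaces}
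We refer to \cite{BGP}, \cite{P2} and \cite{Ka} for the basic theory. In a noncollapsing sequence of Alexandrov spaces, the boundaries converge to the boundary. If $\gamma$ is a geodesic of length $\ell\le1$ starting on $\pa X$, the concavity of the distance from the boundary gives
\begin{equation}\label{eq:bdy}
|\gamma(t),\pa X|\ge c(\kappa)\,\frac t\ell\,|\gamma(\ell),\pa X|,\qquad c(\kappa)>0.
\end{equation}

In the rest of this section, $U$ is an $n$-dimensional open subset of a compact length space, and every point of $U$ has a neighborhood in which the four-point comparison for curvature $\ge\kappa$ holds. If $B(x,R)\subset U$, then the Toponogov, Bishop--Gromov and Poincar\'e inequalities hold in $B(x,R/100)$. Points of $U$ have small compact convex neighborhoods, and in a noncollapsing sequence these can be chosen to converge.

\begin{thm}[{\cite[\S\S2--3]{P4}}]\label{thm:hinge}
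Let $[ay]\subset U$ be a geodesic, $\gamma$ a geodesic starting at $y$, and $\kappa'<\kappa$. For small $t>0$, the $\kappa'$-comparison angle $\tilde\angle ay\gamma(t)$ is at most the angle between $[ya]$ and $\gamma$.
\end{thm}

Let $\operatorname{md}_\kappa$ be the solution of $f''+\kappa f=1$ with $f(0)=f'(0)=0$.

\begin{lem}\label{lem:concave}
Let $a\in U$, and let $O\subset U$ be an open subset of a small ball around $a$. Suppose that for almost every $y\in O$ all geodesics from $a$ to $y$ lie in $U$. Then $f=\operatorname{md}_\kappa\circ d_a$ satisfies $f''+\kappa f\le1$ along all geodesics in $O$.
\end{lem}

\begin{proof}
The points $y$ in question form an open set $O'$ of full measure, and the inequality holds in $O'$ by Theorem \ref{thm:hinge}. On $O\setminus\{a\}$ the function $d_a$ is locally, up to a constant, the distance from a nearby sublevel set. Hence $f$ is locally semiconcave on $O$. By volume comparison, almost every short geodesic in $O$ lies in $O'$ at almost all times. The inequality holds along such a geodesic, because the singular part of $f''$ is nonpositive. It holds along the other geodesics by approximation.
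\end{proof}

\subsection{Calculus}
Put $K=(n-1)\kappa$. The convex neighborhoods in $U$ are noncollapsed $\mathrm{RCD}(K,n)$ spaces \cite{P3}, \cite{ZZ}. Therefore the following local facts hold in $U$.

\begin{itemize}
\item[(C1)] (\cite{Gi}, \cite{Han}) Let $u$ be locally Lipschitz with $\Delta u\in H^1_{\rm loc}$. Then $\Hess u\in L^2_{\rm loc}$, $\operatorname{tr}\Hess u=\Delta u$, $|\nabla|\nabla u||\le|\Hess u|$, and weakly
\[
\tfrac12\Delta|\nabla u|^2\ge|\Hess u|^2+\ip{\nabla u}{\nabla\Delta u}+K|\nabla u|^2.
\]
Solutions of $\Delta u=\lambda^2u$ are locally Lipschitz, with the usual interior estimates.
\item[(C2)] (\cite{GT}) For such $u$, we have $(u\circ\gamma)''=\Hess u(\gamma',\gamma')$ along almost every geodesic of an optimal transport with bounded densities.
\item[(C3)] (\cite{CM}) Call the maximal open segments in $U$ of geodesics from $a$ the \emph{rays} of $d_a$. The volume of $U$ disintegrates along the rays, with positive locally Lipschitz densities $h$. On an open set where $\Delta d_a\le b$, with $b$ continuous, we have $(\log h)'\le b$.
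\item[(C4)] (\cite{AH}) Under noncollapsing convergence, Sobolev functions with bounded norms subconverge, and their gradients converge weakly. Gradients of distance functions converge strongly in $L^2_{\rm loc}$, and so do those of convergent functions with bounded Laplacians.
\end{itemize}
The statement (C3) is first obtained in convex neighborhoods. The local densities fit together since they are unique up to a constant factor on each ray.

Let $u$ be as in (C1), let $f$ be a locally Lipschitz function with $f''\le\mu$, and let $\omega\ge0$ be Lipschitz with compact support in $U$. Then
\begin{equation}\label{eq:rellich}
\int\ip{\nabla f}{\nabla u}\bigl(\ip{\nabla\omega}{\nabla u}+\omega\Delta u\bigr)
+\tfrac12\omega\ip{\nabla f}{\nabla|\nabla u|^2}+\mu\,\omega|\nabla u|^2\ \ge0 .
\end{equation}
Indeed, the measure $e^{tf}\vol$ has Ricci curvature $\ge K-t\mu$ for $t>0$. Test its Bochner inequality with $\omega e^{-tf}$, divide by $t$, and let $t\to\infty$.

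\subsection{Gluing}
We use Petrunin's theorem in its local form. His proof checks the comparison along short broken geodesics, and involves only a neighborhood of the given point.

\begin{thm}[{\cite[\S2]{P1}, cf.\ \cite{GL}}]\label{thm:pet}
Let $X_1,X_2$ be $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$. Let $\iota$ be a length-preserving homeomorphism between open subsets of $\pa X_1$ and $\pa X_2$. Then the space glued by $\iota$ has curvature $\ge\kappa$ near every point of these subsets.
\end{thm}

Let $Y$ be glued from $X$, and put $\Gamma=\pi(\pa X)$. The definition of the quotient metric gives the following.
\begin{itemize}
\item[(G)] If $\delta=|x,\pa X|>0$, then $|\pi(x),\Gamma|=\delta$. The ball $B(x,\delta/2)$ is the full preimage of $B(\pi(x),\delta/2)$, and is mapped isometrically onto it.
\end{itemize}
In particular $\pi$ is injective on the interior of $X$ and preserves volume.

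\section{Descriptions of blow-up limits}\label{sec:limit}

From now on we assume (T).

\subsection{The differential of the gluing map}
All tangent cones of $X$ have density at least some $v>0$.

\begin{defn}
A \emph{conical gluing} is a surjective $1$-Lipschitz map $C_1\sqcup\dots\sqcup C_m\to T$ between $n$-dimensional nonnegatively curved cones of density $\ge v$ which preserves norms, commutes with dilations and satisfies (G). We call the $C_j$ its \emph{sheets}.
\end{defn}

The density of $T$ is the sum of those of the sheets. So $m\le1/v$, and the conical gluings form a compact family. The next lemma is the counterpart of the norm preservation in \cite[\S4.2]{YZ}.

\begin{lem}\label{lem:diff}
For every $y\in Y$ the set $\pi^{-1}(y)$ is finite, and
\begin{equation}\label{eq:ratio}
|x,\pi^{-1}(y)|\,/\,|\pi(x),y|\to1\qquad\text{as }\pi(x)\to y .
\end{equation}
Every rescaling limit of $\pi$ at $y$ is a conical gluing with the sheets $T_xX$, $x\in\pi^{-1}(y)$. Moreover $\pi$ preserves the lengths of curves.
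\end{lem}

\begin{proof}
Let $d\pi:T_xX\to T$ be a rescaling limit at $x\in\pi^{-1}(y)$. By (G), an interior ray from the vertex of $T_xX$ is mapped to a unit speed curve $c$ with $c(0)=o$. For $t>0$ this curve is a local geodesic avoiding $o$. Since $T$ is a cone, $(|c|^2)''=2$. Together with $0\le|c(t)|\le t$ this gives $|c(t)|=t$, so $c$ is radial. Thus $d\pi$ preserves norms and commutes with dilations.

The interiors of the cones at distinct preimages have disjoint images, so there are at most $1/v$ preimages. Rescaling by $|x,\pi^{-1}(y)|$ gives \eqref{eq:ratio}, and hence the limit map is surjective. By \eqref{eq:ratio}, a curve and its image have the same upper metric speed at every time, and so the same length.
\end{proof}

\subsection{A uniformly conical point}
Let $U\subset Y$ be the open set of points near which $Y$ has curvature $\ge\kappa$, and put
\[
Z=Y\setminus U\subset\Gamma,\qquad\rho=|Z,\cdot\,| .
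\]
By the globalization theorem \cite{BGP}, we have to show that $Z$ is empty. Suppose that it is not.

\begin{prop}\label{prop:baire}
There is a point $z\in Z$ with the following properties.
\begin{enumerate}
\item For $w\in Z$ near $z$, the fiber $\pi^{-1}(w)$ consists of $m$ points $x^1(w),\dots,x^m(w)$ depending continuously on $w$. Moreover $|x,\pi^{-1}(w)|\le2|\pi(x),w|$ whenever $\pi(x)$ is near $z$.
\item Let $w_i\in Z$, $w_i\to z$ and $r_i\to0$. Then a subsequence of the maps $\pi$, rescaled by $r_i^{-1}$ at $w_i$ and its preimages, converges to a conical gluing $\bigsqcup C_j\to T$, and $C_j$ is isometric to $T_{x^j(z)}X$.
\item The limit $Z_\infty$ of $Z$ spans a Euclidean factor $\R^k$ of $T$, and every $C_j$ splits off $\R^k$.
\end{enumerate}
\end{prop}

We call these limits the \emph{blow-ups} at $z$, and $\R^k$ the \emph{axis}.

\begin{proof}
Let $Z_{m,l}$ be the set of $w\in Z$ which have exactly $m$ preimages, at mutual distances $\ge1/l$, and satisfy the inequality in (1) whenever $|\pi(x),w|<1/l$. These sets are closed, and they cover $Z$ by Lemma \ref{lem:diff}. By Baire's theorem one of them contains a nonempty open subset $O$ of $Z$. After shrinking $O$, we have (1) at all of its points.

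Fix metrics for the pointed convergence of spaces and of maps. For $w\in O$, let $e(w,r)$ be the supremum, over $s,t\le r$ and all $j$, of the following quantities:
\begin{itemize}
\item the distance from $\pi$, rescaled by $s^{-1}$ at $w$, to the family of conical gluings;
\item the distance between $(s^{-1}X,x^j(w))$ and $(t^{-1}X,x^j(w))$.
\end{itemize}
This is lower semicontinuous in $w$ and decreases to $0$ as $r\to0$. Hence for each $\epsilon>0$ the interiors of the closed sets $\{e(\cdot,r)\le\epsilon\}$, $r>0$, have dense union. A point $z$ lying in these unions for all $\epsilon=1/l$ satisfies (2).

Apply (2) to sequences converging to other points of $Z_\infty$. It shows that each $w\in Z_\infty$ is a vertex of $T$, that $x^j(w)$ is a vertex of $C_j$, and that $x^j$ is isometric on $Z_\infty$. Two vertices of a cone lie on a line. So the splitting theorem gives (3).
\end{proof}

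\subsection{The gluing involution}
The next proposition is essentially contained in \cite{GL}. We give a proof modeled on \cite[\S\S4.3--4.4]{YZ}.

\begin{prop}\label{prop:corner}
Some $C_j$ is not a half-space. In particular $k\le n-2$ for every blow-up.
\end{prop}

\begin{proof}
Suppose that all $C_j$ are half-spaces, and let $N$ be the preimage of a small neighborhood of $z$. The densities at the points of $N\cap\pa X$ are close to $1/2$. So the fibers of $\pi$ in $N$ have at most two points, and exchanging them defines an involution $\iota$ of $N\cap\pa X$. It is continuous at its fixed points.

Let $x\ne\iota(x)$ and $y=\pi(x)$. All sufficiently small balls near $y$ are close to Euclidean balls after rescaling, with an error tending to $0$ as $y\to z$. For $y\in U$ this follows from the Bishop--Gromov inequality, since the density at $y$ is close to $1$. For $y\in Z$ we have $m=2$, so all blow-ups are $\R^n$. This settles the balls whose radius is at least a fixed fraction of their distance from $Z$, and the Bishop--Gromov inequality settles the others.

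It follows that all points of $\Gamma$ near $y$ have two preimages. If $\iota$ is discontinuous at $x$, there are thus distinct identified points arbitrarily close to $x$. Suppose this happens for a sequence $y\to z$, and rescale so that the two points are at distance one. In the limit we get a map from a half-space to $\R^n$ which is locally isometric in the interior and is not injective. This is impossible.

So $\iota$ is continuous if $N$ is small. It preserves lengths because $\pi\circ\iota=\pi$. Glue two copies of $N$ by $\iota$. The result has curvature $\ge\kappa$ locally by Theorem \ref{thm:pet}. Near $z$, the space $Y$ is its quotient by the isometry exchanging the copies. Hence $z\in U$, a contradiction.
\end{proof}

\subsection{Reduction to the case without boundary}
For $w\in Z$ near $z$ and small $r$, the space $(r^{-1}Y,w)$ is close to a blow-up, and it depends continuously on $(w,r)$. Having boundary is an open and closed condition on blow-ups. Hence either all blow-ups have boundary or none has.

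Suppose all have, and let $D$ be the closure of the Alexandrov boundary of $U$. In any rescaling limit, $D$ converges to the boundary away from the limit of $Z$. Since $k\le n-2$, the set $D$ meets every small ball around $w$. Thus $Z\subset D$ near $z$. In a blow-up, or in a tangent cone at a point of $Z$ near $z$, each limit point of $Z$ is a boundary point, since its rescaled neighborhoods are close to blow-ups. So in all these cones the limit of $D$ is exactly the boundary.

Now glue two copies of $Y$ along $D$. The new space is glued from $X\sqcup X$ and contains $Y$ isometrically. By the doubling theorem it has curvature $\ge\kappa$ locally outside the copies of $Z$. Its blow-ups at $z$, and its tangent cones at nearby points of $Z$, are the doubles of the old ones.

In what follows we use only that $U$ has curvature $\ge\kappa$ locally, Lemma \ref{lem:diff} at points of $Z$ near $z$, and the conclusions of Propositions \ref{prop:baire} and \ref{prop:corner}. From these we shall prove that the four-point comparison holds near $z$. We may therefore pass to the double, and \emph{assume that no blow-up has boundary}.

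\begin{lem}\label{lem:PI}
In a neighborhood of $z$ the following hold.
\begin{enumerate}
\item $Z$ is bi-Lipschitz to a subset of $\R^{n-2}$.
\item The volume is Ahlfors $n$-regular and supports a $(1,1)$-Poincar\'e inequality.
\item $\vol(B(w,r)\cap\{\rho<s\})\le Cs^2r^{n-2}$ for $w\in Z$ and $s\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_1$ not be a half-space, and let $\R^l$, $l\le n-2$, be its maximal Euclidean factor. Let $F$ be the distance map of an $(l,\delta)$-strainer at $x^1(z)$. Suppose $F\circ x^1$ is not bi-Lipschitz on $Z$ near $z$. Then some blow-up has a second vertex in $C_1$, in a direction $O(\delta)$-orthogonal to the strainer. The line through it gives an $(l+1,O(\delta))$-strainer at the vertex of $C_1$, which is impossible for small $\delta$. This proves (1).

The lower volume bound is inherited from $X$. A ball $B(w,r)$ with $w\in Z$ is covered by the images of the balls $B(x^j(w),2r)$. This gives the upper volume bound for it, and a Poincar\'e inequality on each of the $m$ parts. Since $T\setminus Z_\infty$ is connected for every blow-up, compactness shows that the parts are joined in $U\cap B(w,Cr)$ by chains of boundedly many balls of radius comparable to $r$. So the Poincar\'e inequality holds for $B(w,r)$, with a fixed dilation. Any other ball is either contained in a comparable ball of this kind, or is much smaller than its distance from $Z$ and is handled by the comparison theorems in $U$. This proves (2), and (3) follows.
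\end{proof}

Consequently the Sobolev--Poincar\'e inequalities, the Rellich theorem, local boundedness of subsolutions and the Harnack inequality hold near $z$; see \cite{HK}. By (3) and a logarithmic cutoff, $Z$ has zero $2$-capacity near $z$.

\section{Transversal geodesics}\label{sec:trans}

We begin with a statement about a single Alexandrov space. Its proof combines approximation by finite sets, as in \cite{CH}, with Minty's parametrization of monotone relations.

\begin{lem}\label{lem:null}
Let $A$ be a compact $n$-dimensional Alexandrov space, and let $E\subset A\setminus\pa A$ and $P\subset\pa A$ be compact. Assume that no $T_xA$, $x\in P$, is a half-space. Given a continuous function $\varphi$ on $P$, call $x\in P$ a \emph{foot} of $a\in E$ if it minimizes $\varphi+d_a$ on $P$. Suppose that for each $x$, all geodesics from $x$ to points of $E$ with foot $x$ have the same direction $\xi(x)$. Then $\vol E=0$.
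\end{lem}

\begin{proof}
Let $P_0$ be the compact set of feet and $s=|E,\pa A|$. Let $b(x)$ be the point at distance $s$ from $x\in P_0$ in the direction $\xi(x)$. By the hypothesis, $b$ is continuous and the geodesic from $x$ to $b(x)$ is unique.

\emph{Step 1.} Fix $x\in P_0$ and write $T_xA=\R^l\times L$, where the cone $L$ contains no line. Then $l\le n-2$. We write vectors as $\xi=(\xi',\xi'')$. For $\tilde x$ near $x$, let $(v,y)$ be the vector of length $|x\tilde x|$ along a geodesic to $\tilde x$. If $\xi$ is a direction from $x$ to a point $c$, then
\begin{equation}\label{eq:first}
d_c(\tilde x)\le d_c(x)-\ip{\xi'}{v}-\ip{\xi''}{y}+C|x\tilde x|^2 .
\end{equation}

The link of $L$ has diameter $<\pi$. So the Bishop--Gromov inequality gives $\int\ip{\eta}{y}\,d\eta>0$ for $y\ne0$, where $\eta$ runs over the link. Hence there are finitely many directions $\eta_\mu$ in $L$ and rational weights $t_\mu>0$ with $\sum t_\mu\ip{\eta_\mu}{y}\ge2|y|$ for all $y$.

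Let $e_1,\dots,e_l$ be an orthonormal basis of $\R^l$. From a fixed countable dense subset of $A$, choose points $c_\mu$ and $c_\nu^\pm$ all of whose directions from $x$ are very close to $\eta_\mu$ and $\pm e_\nu$ respectively. Put
\[
h=\sum_\mu t_\mu d_{c_\mu}+3\sum_\nu d_{c_\nu^-},\qquad F=(d_{c_1^+},\dots,d_{c_l^+}).
\]
Let $\xi$ be a direction from $x$ to any point $a\in E$. There is $\tau\in[1,5]^l$ for which the terms containing $v$ cancel when we sum \eqref{eq:first} for $G=h+\tau\cdot F+d_a$. This $\tau=\tau_x(\xi')$ is an affine function of $\xi'$, close to $(3,\dots,3)-\xi'$. For some integer $N$ and all $\tilde x\in B(x,1/N)$ we obtain
\begin{gather}
G(\tilde x)\le G(x)-\tfrac12|y|+N|x\tilde x|^2,\label{eq:G}\\
|x\tilde x|\le2|F(\tilde x)-F(x)|+2|y|.\label{eq:F}
\end{gather}
The second inequality follows from the first variation formula.

\emph{Step 2.} The set $P_0$ is a countable union of sets $P'$, on each of which $l,h,F,N$ are the same and whose diameter is less than $1/(64N)$. Let $x\ne\tilde x$ be points of $P'$, and let $a,\tilde a\in E$ satisfy
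\begin{equation}\label{eq:mono}
|ax|+|\tilde a\tilde x|\le|a\tilde x|+|\tilde ax| .
\end{equation}
Let $\tau$ and $\tilde\tau$ correspond to directions from $x$ to $a$ and from $\tilde x$ to $\tilde a$, and put $J=F(\tilde x)-F(x)$. Adding the two inequalities \eqref{eq:G} and using \eqref{eq:mono} and \eqref{eq:F}, we get
\[
(\tau-\tilde\tau)\cdot J\le-\tfrac12|y|+16N(|J|^2+|y|^2)<17N|J|^2 .
\]
Therefore
\begin{equation}\label{eq:minty}
\tau+17NF(x)\ne\tilde\tau+17NF(\tilde x).
\end{equation}

\emph{Step 3.} Choose a foot $x(a)$ for each $a\in E$. Suppose $\vol E>0$. Then for some $P'$ the set $\{a\mid x(a)\in P'\}$ has outer measure $\mu>0$.

Fix a small $\epsilon>0$. Let $E'$ be the part of this set where all directions from $x(a)$ to $B(b(x(a)),\delta)$ are $\epsilon$-close to $\xi(x(a))$. For small $\delta$, the outer measure of $E'$ is at least $\mu/2$. Let $P_i$ be finite sets increasing to a dense subset of $x(E')$. For $x\in P_i$, let $E_x$ be the set of $a\in\overline{E'}$ for which $x$ minimizes $\varphi+d_a$ on $P_i$. Let $D_x$ be the compact set of directions from $x$ to $E_x$.

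For large $i$ we have $D_x\subset B(\xi(x),\epsilon)$ for all $x\in P_i$. Indeed, geodesics from $x_i\in P_i$ to $a_i\in E_{x_i}$ subconverge to a geodesic from $x$ to $a$, where $x$ is a foot of $a$. So their points at distance $s$ from $x_i$ tend to $b(x)=\lim b(x_i)$.

Since $\R^l\subset\pa T_xA$, \eqref{eq:bdy} gives $|\xi(x)''|\ge c>0$. In the coordinates $\xi'$ and $\eta=\xi''/|\xi''|$, the volume element of $\Sigma_x$ is $(1-|\xi'|^2)^{(n-l-2)/2}d\xi'\,d\eta$. Let $D_x'\subset\R^l$ be the projection of $D_x$. Volume comparison gives
\[
\vol E_x\le C\vol D_x\le C\epsilon^{\,n-l-1}\mathcal H^l(D_x').
\]
Points of $E_x$ and $E_{\tilde x}$ satisfy \eqref{eq:mono}. By \eqref{eq:minty}, the sets $\tau_x(D_x')+17NF(x)$, $x\in P_i$, are disjoint. They lie in a fixed bounded subset of $\R^l$, so $\sum_x\mathcal H^l(D_x')\le C$. Since $n-l-1\ge1$, we conclude that $\mu\le C\epsilon$, with $C$ independent of $\epsilon$. This is a contradiction.
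\end{proof}

\begin{prop}\label{prop:trans}
Suppose that $C_j$ is not a half-space, and let $\delta>0$. For $w\in Z$ sufficiently close to $z$ and sufficiently small $r$, put
\[
E_0=\{a\in\bar B(x^j(w),r)\mid |a,\pa X|\ge\delta r\}.
\]
Then for every $y\in U\cap B(w,r)$ and almost every $a\in E_0$, all geodesics from $\pi(a)$ to $y$ lie in $U$.
\end{prop}

\begin{proof}
We first show that a geodesic $\gamma$ from $\pi(a)$ to a point $w'\in Z\cap\bar B(w,3r)$ meets $\Gamma$ only at $w'$. Let $y_0$ be its first point on $\Gamma$. The part before $y_0$ lifts to a geodesic of $X$. By \eqref{eq:bdy}, the point at distance $t\le\delta r$ before $y_0$ is at distance at least $c\delta t$ from $\Gamma$.

Suppose $y_0\ne w'$ for a sequence with $w\to z$ and $r\to0$. Take the blow-up at the points $w'$ with the scales $|y_0w'|\le4r$. The limit of $\gamma$ is a radial segment which has one point other than $o$ on the limit of $\Gamma$, and another point off it. This is impossible, since the limit of $\Gamma$ is invariant under dilations. So $\gamma$ lifts to a geodesic from $a$ to $x^j(w')$.

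Now let $P=x^j(Z\cap\bar B(w,3r))$ and $\varphi=|\pi(\cdot),y|$. The tangent cones at the points of $P$ are close to $C_j$, and are not half-spaces. By the above, the set $E$ of those $a\in E_0$ for which some geodesic from $\pi(a)$ to $y$ meets $Z$ is the compact set where $\min_P(\varphi+d_a)=|\pi(a),y|$.

Take two geodesics from a foot $x$ to points of $E$ with that foot, and one geodesic from $\pi(x)$ to $y$. In a tangent cone of $Y$ at $\pi(x)$ they give two lines with a common ray. The lines coincide, because the cone is nonnegatively curved. Both directions at $x$ are interior by \eqref{eq:bdy}, and $d\pi$ is injective on the interior. So the two directions are equal, and Lemma \ref{lem:null} gives $\vol E=0$.
\end{proof}

\section{Bochner's inequality across the singular set}\label{sec:bochner}

In this section a \emph{solution} is a function $u\in H^1_{\rm loc}(O)$, on an open set $O$ near $z$, such that $|u|\le1$ and $\Delta u=\lambda^2u$ weakly for some $\lambda\ge1$. We put
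\[
Q=|\nabla u|^2,\qquad\sigma=\frac1{n+1},\qquad p=2-\sigma .
\]
The conjugate exponent $p'=2+1/n$ is less than $3$, and less than the Sobolev exponent $np/(n-p)$. For $w\in Z$ and $r\le\lambda^{-4}$ with $\bar B(w,20r)\subset O$, set
\[
M(w,r)=1+\Bigl(\fint_{B(w,20r)}Q\Bigr)^{1/2},\qquad
H(w,r)=r\Bigl(\fint_{B(w,20r)}|\Hess u|^p\Bigr)^{1/p}.
\]
H\"older's inequality and Lemma \ref{lem:PI}(3) give, for a ball $B$ of radius $R$ centered on $Z$,
\begin{equation}\label{eq:holder}
\Bigl(\fint_B|\Hess u|^p\Bigr)^{2/p}\le C\fint_B(\rho/R)^\sigma|\Hess u|^2 .
\end{equation}

We shall argue twice by contradiction, with a sequence of solutions, points $w_i\to z$ and scales $r_i\to0$. We then rescale the metric by $r_i^{-1}$ and pass to a blow-up $T$. We subtract from each solution its mean on $B(w_i,20r_i)$ and divide by $r_iM(w_i,r_i)$. The resulting \emph{normalized sequence} $u_i$ satisfies
\begin{equation}\label{eq:normal}
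\fint_{B(w_i,20)}|\nabla u_i|^2\le1,\qquad|\Delta u_i|\le r_i^{1/2},\qquad|\nabla\Delta u_i|\le r_i^{3/2}|\nabla u_i| .
\end{equation}

\subsection{Preliminary estimate}

\begin{lem}\label{lem:morrey}
For $w\in Z$ near $z$ and small $s\le r$, we have
\begin{gather}
M(w,s)^2\le C(r/s)^{\sigma/4}M(w,r)^2,\label{eq:morrey}\\
\int_{B(w,2r)\cap\{s\le\rho\le2s\}}|\Hess u|^2\le Cr^{n-2}(r/s)^{\sigma/4}M(w,r)^2.\label{eq:shell}
\end{gather}
In particular $\Hess u\in L^p_{\rm loc}(O)$, $|\nabla u|\in W^{1,p}_{\rm loc}(O)$ and $\nabla Q\in L^1_{\rm loc}(O)$.
\end{lem}

\begin{proof}
By iteration, it suffices for \eqref{eq:morrey} to find $\vartheta\in(0,1/10)$ with $M(w,\vartheta r)^2\le\vartheta^{-\sigma/4}M(w,r)^2$. A normalized sequence of counterexamples subconverges in $L^2$ to a function of finite energy on $B(o,20)\subset T$. The limit is harmonic off $Z_\infty$, and hence everywhere, since $Z_\infty$ has zero capacity. As $T$ is nonnegatively curved, its gradient is bounded by a uniform constant on $B(o,10)$. Caccioppoli's inequality now gives $\limsup\fint_{B(w_i,20\vartheta)}|\nabla u_i|^2\le C$, with $C$ independent of $\vartheta$. For small $\vartheta$ this is a contradiction.

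On a ball $B$ of radius $s/10$ centered in $\{\rho\ge s\}$, (C1) gives $\int_B|\Hess u|^2\le Cs^{-2}\int_{2B}Q$. Summing, and using \eqref{eq:morrey} and Lemma \ref{lem:PI}(1), we get \eqref{eq:shell}. The last assertions follow from \eqref{eq:holder}, the vanishing of the capacity of $Z$, and the Sobolev inequality.
\end{proof}

\subsection{The flux estimate}
Fix a smooth function $\psi:[0,\infty)\to[0,1]$, nonincreasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. A \emph{bump} at $(w,r)$ is a product of $\psi(d_w/r)$ with at most $N_0$ factors of the form $1-\psi(d_{w'}/r)$. Here $N_0$ bounds the number of $r/4$-separated points in a ball of radius $2r$ near $z$.

\begin{prop}\label{prop:flux}
Let $\eta>0$. If $w\in Z$ is sufficiently close to $z$ and $r$ is sufficiently small, depending only on $\eta$, then for every bump $\chi$ at $(w,r)$ and every solution as above,
\[
\int\ip{\nabla\chi}{\nabla Q}\le\eta\,r^{n-2}M(w,r)\bigl(H(w,r)+rM(w,r)\bigr).
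\]
\end{prop}

\begin{proof}
Suppose not. Take a normalized sequence, and put $g_i=|\nabla u_i|$ and $\alpha_i=H(w_i,r_i)/M(w_i,r_i)+r_i$. Then
\[
\|\Hess u_i\|_{L^p(B(w_i,20))}\le C\alpha_i,\qquad\int\ip{\nabla\chi_i}{\nabla g_i^2}>\eta\alpha_i .
\]
The last integral is bounded by \eqref{eq:holder}, \eqref{eq:shell} and the Sobolev inequality. So $\alpha_i$ is bounded.

Let $c_i\to c$ be the mean of $g_i$, and put $q_i=(g_i^2-c_i^2)/\alpha_i$. The functions $(g_i-c_i)/\alpha_i$ are bounded in $W^{1,p}$. Hence $q_i$ is bounded in $W^{1,s}$ for some $s>1$, and subconverges to a function $q$. The bumps subconverge to a Lipschitz function $\chi\ge0$ supported in $\bar B(o,1)$, with strong convergence of gradients by (C4). Therefore
\[
\int\ip{\nabla\chi}{\nabla q}\ge\eta .
\]
We obtain a contradiction by showing that $q$ is subharmonic on $B(o,2)$.

If $\alpha_i$ has a positive limit, then $q$ is, up to a positive factor and an additive constant, the squared gradient of a harmonic function on a ball of $T$. It is subharmonic by (C1) on $T$.

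So let $\alpha_i\to0$. Then $q=2c\lim(g_i-c_i)/\alpha_i$ belongs to $W^{1,p}$. Since $r_i^2/\alpha_i\to0$, (C1) gives $\Delta q\ge0$ off the axis. If $k\le n-3$, the cutoff of the $\delta$-neighborhood of the axis has gradient tending to $0$ in $L^{p'}$, and we are done.

It remains to consider $T=\R^{n-2}\times L_\theta$, where $L_\theta$ is the cone over a circle of length $\theta\le2\pi$. Off the axis $T$ is flat, and the limit of $u_i$ is harmonic with gradient of constant length. Hence this gradient $V$ is parallel. Take uniformly Lipschitz functions converging strongly in $H^1$ to local flat coordinates. Their gradients are asymptotically orthonormal in $L^2$. The components of $\Hess u_i/\alpha_i$ along these gradients subconverge weakly, and define a symmetric tensor $S\in L^p$. By \eqref{eq:normal},
\[
\operatorname{tr}S\ \text{is constant},\qquad dq=2S(V,\cdot).
\]
Consider the distribution
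\[
\mathcal R=\tfrac12\Hess q-\pa_VS,\qquad\operatorname{tr}\mathcal R=\tfrac12\Delta q .
\]
It is defined off the axis, and on the whole ball if $\theta=2\pi$. It is the linearized curvature of the planes containing $V$.

If $\theta=2\pi$, then $T=\R^n$, and at most one sheet is a half-space by Proposition \ref{prop:corner} and volume. So there is an open half-space $\Omega$, with the axis in its boundary, which is covered by the sheets that are not half-spaces.

\begin{slem}\label{slem}
Let either $D'=D$ be a small ball in $B(o,2)$ away from the axis, or $\theta=2\pi$, $D=B(o,2)$ and $D'=D\cap\Omega$. Then, as a distribution in $(a,x)\in D'\times D$,
\begin{equation}\label{eq:index}
\int_0^1s^2\,\mathcal R_{a+s(x-a)}(x-a,x-a)\,ds\ge0 .
\end{equation}
\end{slem}

\begin{proof}
Let $\phi(a)\ge0$ and $\omega(x)\ge0$ be test functions. In the second case, assume first that $\phi$ is supported in the interior of a sheet. Choose nonnegative, uniformly Lipschitz approximations $\phi_i$ and $\omega_i$, converging uniformly, strongly in $H^1$, and with their supports.

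For large $i$, almost every $a\in\operatorname{supp}\phi_i$ and almost every $x\in\operatorname{supp}\omega_i$, the geodesic $\gamma:[0,1]\to Y$ from $a$ to $x$ lies in $U$. Moreover $d_a$ satisfies the comparison inequality of Lemma \ref{lem:concave} near these geodesics and on $U\cap\operatorname{supp}\omega_i$. This is clear in the first case. In the second it follows from Proposition \ref{prop:trans}, Fubini's theorem and Lemma \ref{lem:concave}.

Put $f_a=d_a^2/2$. By (C2),
\[
R_i(a,x):=\ip{\nabla f_a}{\nabla u_i}(x)-u_i(x)+u_i(a)=\int_0^1s\Hess u_i(\gamma',\gamma')\,ds .
\]
We apply \eqref{eq:rellich} to $f_a$ with $\mu=1+Cr_i^2$. The support of $\omega_i$ may meet $Z$, since $\delta^{-1}\int_{\{\rho<\delta\}}g_i^2\to0$ locally as $\delta\to0$ by \eqref{eq:morrey}. Integrating the term $\omega_ig_i^2$ by parts, we get
\begin{equation}\label{eq:Ri}
\int R_i\bigl(\ip{\nabla\omega_i}{\nabla u_i}+\omega_i\Delta u_i\bigr)+\tfrac12\omega_i\ip{\nabla f_a}{\nabla g_i^2}\,dx\ge-Cr_i^2 .
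\end{equation}

By (C3), the map $x\mapsto\gamma(s)$ pushes the volume to a measure with density at most $(1+o(1))s^{-n}$, supported in $B(a,Cs)$. Integrating in $a$ as well, we see that $\alpha_i^{-1}|\Hess u_i|(\gamma(s))$ is bounded in $L^p(da\,dx)$, uniformly in $s$.

For fixed $s$, these maps converge to the Euclidean contractions, for which the density bound is an equality. So the push-forward of a continuous density converges in $L^1$, and hence in $L^{p'}$. The velocities $\gamma'(s)=\nabla f_a/s$ converge strongly by (C4). It follows that $R_i/\alpha_i$ converges weakly in $L^p$ to
\[
R(a,x)=\int_0^1s\,S_{a+se}(e,e)\,ds,\qquad e=x-a .
\]

Multiply \eqref{eq:Ri} by $\phi_i(a)/\alpha_i$, integrate in $a$, and let $i\to\infty$. We obtain
\[
\pa_VR\le\tfrac12dq_x(e),
\]
where the derivative is taken in $x$. No derivative of $\phi$ is involved, so the assumption on its support can be dropped. Finally put $\bar q(s)=q(a+se)$. Since $dq=2S(V,\cdot)$,
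\[
\pa_VR=\int_0^1s^2(\pa_VS)(e,e)+s\bar q'\,ds,\qquad
\tfrac12dq_x(e)=\int_0^1\tfrac12s^2\bar q''+s\bar q'\,ds .
\]
Subtracting gives \eqref{eq:index}.
\end{proof}

In the first case of the sublemma, we mollify \eqref{eq:index} by simultaneous translations of $a$ and $x$, and let $x\to a$. This shows that $\mathcal R\ge0$ off the axis.

\emph{Case (a): $\theta<2\pi$.} The parallel field $V$ is tangent to the axis. Let $v$ be the coordinate on the axis and $(t,\beta)$ polar coordinates on $L_\theta$. Let $\chi\ge0$ be any Lipschitz test function, and put $\chi_0(v)=\chi(v,o)$ and $\xi(t)=\psi(t/\delta)$. Evaluate $\mathcal R\ge0$ on the unit vector $e_\beta$, and test with the bounded function $-\chi_0t\xi'\ge0$. Since $\Hess q(e_\beta,e_\beta)=q_t/t+q_{\beta\beta}/t^2$, we get
\[
\int\chi_0\,\xi'q_t\le C\int_{\{t<\delta\}}|S|\to0\qquad(\delta\to0).
\]
We may replace $\chi_0$ by $\chi$, with an error at most $C\int_{\{t<\delta\}}|\nabla q|$. Testing $\Delta q\ge0$ with $\chi(1-\xi)$ now gives $\int\ip{\nabla\chi}{\nabla q}\le0$.

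\emph{Case (b): $\theta=2\pi$.} Let $e$ be a vector pointing out of $\Omega$ transversally, and write points as $y+te$ with $y\in\pa\Omega$. Integrate $\mathcal R(e,e)$ in $y$ against a nonnegative test function supported in $B(o,2)\cap\pa\Omega$. For $t$ near $0$ the result is the derivative of a function $F\in L^p$, which is nondecreasing on each side of $0$.

Mollify \eqref{eq:index} by translations along $\pa\Omega$. The left side becomes continuous in the variables along $\pa\Omega$, so we may take $a=y+t_0e$ and $x=y+t_1e$. This gives
\[
(t_1-t_0)^2F(t_1)\ge2\int_{t_0}^{t_1}(t-t_0)F(t)\,dt
\]
for almost all small $t_0<0<t_1$. Letting $t_1\downarrow0$ and then $t_0\uparrow0$, we find $F(0+)\ge F(0-)$. So $F$ is nondecreasing, and $\mathcal R(e,e)\ge0$ on $B(o,2)$. Summing over an orthonormal basis of such vectors $e$, we obtain $\Delta q\ge0$. This completes the proof.
\end{proof}

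\subsection{Regularity of solutions}

\begin{thm}\label{thm:reg}
There is a neighborhood $W$ of $z$ such that every solution on an open set $O\subset W$ satisfies $\Hess u\in L^2_{\rm loc}(O)$ and $|\nabla u|\in L^\infty_{\rm loc}(O)$.
\end{thm}

\begin{proof}
Below, $C$ depends only on $n$ and the constants of Lemma \ref{lem:PI}. We choose $\eta$ small in terms of these, and take $W$ from Proposition \ref{prop:flux}. Fix a Lipschitz cutoff $\zeta\ge0$ with compact support in $O$. Constants $C_u$ may depend also on $u$ and $\zeta$. Put $r_j=2^{-j}$, where $j$ runs over the integers beyond a large $j_0$.

Let $N_j$ be an ordered maximal $r_j/4$-separated subset of $Z$. The function
\[
\chi_j=1-\prod_{w\in N_j}\bigl(1-\psi(d_w/r_j)\bigr)
=\sum_{w\in N_j}\psi(d_w/r_j)\prod_{w'<w}\bigl(1-\psi(d_{w'}/r_j)\bigr)
\]
is a sum of bumps. It equals $1$ near $Z$ and vanishes on $\{\rho\ge r_j\}$. Put
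\begin{gather*}
I_j=\int_{\{\rho\ge r_j\}}\zeta^2|\Hess u|^2,\qquad e_j=I_j-I_{j-1},\\
M_j^2=\sum_{w\in N_j}r_j^{n-2}\zeta(w)^2M(w,r_j)^2,\qquad
H_j^2=\sum_{w\in N_j}r_j^{n-2}\zeta(w)^2H(w,r_j)^2 .
\end{gather*}

Test (C1) with $\zeta^2(1-\chi_j)$, and replace $\zeta$ by $\zeta(w)$ on the support of each bump. The errors are bounded, since $\nabla Q\in L^1_{\rm loc}$. Also $r_jM_j^2\le C_u$ by \eqref{eq:morrey}. So Proposition \ref{prop:flux} gives
\begin{equation}\label{eq:I}
I_j\le C_u+\eta M_jH_j .
\end{equation}
By \eqref{eq:holder} and \eqref{eq:shell},
\begin{equation}\label{eq:H}
H_j^2\le C\sum_{i\ge j-5}2^{-\sigma(i-j)}e_i+C_ur_j .
\end{equation}

Assign to each $w\in N_j$ a parent $w'\in N_{j-1}$ within distance $r_{j-1}/4$. Let $\bar g(w,r)$ be the mean of $|\nabla u|$ on $B(w,20r)$. The Sobolev--Poincar\'e inequality and \eqref{eq:morrey} give
\begin{gather*}
M(w,r_j)\le1+\bar g(w,r_j)+CH(w,r_j),\\
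\zeta(w)\bar g(w,r_j)\le\zeta(w')\bigl(\bar g(w',r_{j-1})+CH(w',r_{j-1})\bigr)+C_ur_j^{1/2}.
\end{gather*}
By Lemma \ref{lem:PI}(1), a point of $N_i$ has at most $C2^{(j-i)(n-2)}$ descendants in $N_j$. Hence Minkowski's inequality yields
\begin{equation}\label{eq:M}
M_j\le C_u+C\sum_{i\le j}H_i .
\end{equation}

Let $0<\alpha\le\sigma/4$, and let $\omega_j\in(0,1]$ be weights with $2^{-2\alpha}\le\omega_{j+1}/\omega_j\le2^{-\alpha}$. Suppose that $\mathcal E=\sum\omega_je_j$ is finite. From \eqref{eq:H}, and from \eqref{eq:M} with Young's inequality for convolutions, we get
\[
\sum\omega_jH_j^2\le C\mathcal E+C_u,\qquad\alpha^2\sum\omega_jM_j^2\le C\mathcal E+C_u .
\]
Since $\omega_i\le2\alpha\sum_{j\ge i}\omega_j$, it follows from \eqref{eq:I} that
\[
\mathcal E\le2\alpha\sum\omega_jI_j\le C_u+C\eta\,\mathcal E .
\]
We choose $\eta$ with $C\eta<1/2$. Then $\mathcal E\le C_u$, independently of $\alpha$ and of the weights.

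If $\sum2^{-2\alpha j}e_j$ is finite, we apply this to $\omega_j=\min\{2^{-\alpha j},2^{\alpha J-2\alpha j}\}$ and let $J\to\infty$. This gives $\sum2^{-\alpha j}e_j\le C_u$. By \eqref{eq:shell} we can start with $\alpha=\sigma/4$, and then halve $\alpha$ repeatedly. Thus $\sum e_j\le C_u$, and $\Hess u\in L^2_{\rm loc}(O)$.

Now $|\nabla u|\in H^1_{\rm loc}(O)$. By (C1) it satisfies $\Delta|\nabla u|\ge K|\nabla u|$ off $Z$, and hence on $O$, because $Z$ has zero capacity. So it is locally bounded.
\end{proof}

\section{Proof of the gluing theorem}\label{sec:proof}

Fix a small ball $B=B(z,R)$ with closure in $W$.

\subsection{Laplacian comparison}
We approximate distance functions by logarithms of solutions, in the manner of Varadhan and Agmon. We then use an integral form of the Cheng--Yau estimate \cite{CY}.

\begin{prop}\label{prop:lap}
Let $a\in U\cap B(z,R/10)$ and let $s>0$ be small. Then $\Delta d_a\le C$ weakly on $B(z,R/2)\setminus\bar B(a,2s)$, for some constant $C$.
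\end{prop}

\begin{proof}
Put $A=\bar B(a,s)$, and let $u\in H^1_0(B)$ solve $-\Delta u+\lambda^2u=\lambda^21_A$. Then $0<u\le1$, the function $u$ is continuous, and $u\to1_A$ in $L^2$ as $\lambda\to\infty$. Put $v=\log u$ and $\varphi_\lambda=-v/\lambda$.

First we show that $\varphi_\lambda\to|A,\cdot\,|$ on $B(z,R/2)$. For a cutoff $\zeta$ in $B$, testing with $\zeta^2/u$ gives
\[
\int\zeta^2|\nabla v|^2\le\lambda^2\int\zeta^2+2\int\zeta\ip{\nabla\zeta}{\nabla v}.
\]
So $\varphi_\lambda$ subconverges in $L^2_{\rm loc}$ to a function $\varphi$ with $|\nabla\varphi|\le1$ and $\varphi=0$ on $A$. By Lemma \ref{lem:PI}, $\varphi$ is continuous. Both $\varphi|_U$ and $\varphi\circ\pi$ are locally $1$-Lipschitz. By \eqref{eq:ratio}, $\varphi$ has pointwise Lipschitz constant at most $1$ on $Z$ as well. Hence $\varphi\le|A,\cdot\,|$ on $B(z,R/2)$.

For $0<\theta<1$, testing with $e^{2\theta\lambda|A,\cdot|}u$ gives
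\[
(1-\theta^2)\int e^{2\theta\lambda|A,\cdot|}u^2\le\vol A .
\]
Hence $\varphi\ge\theta|A,\cdot\,|$, which proves the convergence.

On $B\setminus A$ put $P=|\nabla v|^2-\lambda^2=-\Delta v$. By Theorem \ref{thm:reg}, $P\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$. So the inequality
\[
\tfrac12\Delta P\ge\tfrac1nP^2-\ip{\nabla v}{\nabla P}+K|\nabla v|^2
\]
given by (C1) extends across $Z$. Let $0\le\zeta\le1$ be a cutoff in $B\setminus A$ which equals $1$ on the region in the statement. For $N\ge2n+1$, test with $\zeta^{2N}P_+^{N-2}$, and use
\[
(N-1)\int\zeta^{2N}P_+^{N-2}\ip{\nabla v}{\nabla P}
=\int\zeta^{2N}P_+^N-\int P_+^{N-1}\ip{\nabla v}{\nabla\zeta^{2N}} .
\]
Put $\Phi=\zeta^2P_+$, so that $\zeta|\nabla v|\le\Phi^{1/2}+\lambda$. We absorb the term containing $\ip{\nabla\zeta}{\nabla P}$ into the one containing $|\nabla P|^2$. Since $\frac1n-\frac1{N-1}\ge\frac1{2n}$, we obtain
\[
\int\Phi^N\le C\int\Phi^{N-1/2}+C(N+\lambda)\int\Phi^{N-1}+C\lambda^2\int\Phi^{N-2},
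\]
with $C$ independent of $N$ and $\lambda$. By H\"older's inequality, $\|\Phi\|_{L^N}\le C(N+\lambda)$. Since $\Delta\varphi_\lambda=P/\lambda$, the conclusion follows by letting $\lambda\to\infty$ and then $N\to\infty$.
\end{proof}

\subsection{Removal of the singular set}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The necessity of (T) is a basic property of Alexandrov spaces \cite{BGP}. Assume (T). Then $\pi$ preserves lengths by Lemma \ref{lem:diff}. Suppose that $Z\ne\emptyset$, and let $z$ and $R$ be as above. Put $B'=B(z,R/10)$.

Fix $a\in U\cap B'$, and choose a small $s$ with $\bar B(a,2s)\subset U$. For $\delta>0$, let $E$ be the set of $y\in B'$ with $\rho(y)\ge\delta$ which are joined to $a$ by a geodesic meeting $Z$. The ray of $d_a$ through such a point starts on $Z$. Its initial part of length $r<\delta$ lies in $\{\rho\le r\}$. By (C3) and Proposition \ref{prop:lap}, the density on the ray at any point of $E$ is at most a constant times the density at any point of this initial part. Therefore
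\[
\vol E\le\frac Cr\vol\bigl(B\cap\{\rho\le r\}\bigr)\le Cr
\]
by Lemma \ref{lem:PI}(3). Letting $r\to0$, we get $\vol E=0$.

Thus for almost every $y\in B'$, all geodesics from $a$ to $y$ lie in $U$. By Lemma \ref{lem:concave}, the function $f=\operatorname{md}_\kappa\circ d_a$ satisfies $f''+\kappa f\le1$ in $U\cap B'$.

For almost every quadruple $(y;a_1,a_2,a_3)$ in $B(z,R/100)$, the geodesics $[ya_i]$ lie in $U\cap B'$. Apply the last inequality for $a_i$ along $[ya_j]$, together with the first variation inequality at $y$. It shows that the comparison angle $\tilde\angle a_iya_j$ is at most the angle between $[ya_i]$ and $[ya_j]$. The three angles have sum at most $2\pi$, since $y\in U$.

By continuity, the four-point comparison holds for all quadruples near $z$. This contradicts $z\in Z$. Hence $Z$ is empty, and $Y$ has curvature $\ge\kappa$ by the globalization theorem.
\end{proof}

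\end{document}
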